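# Tracy–Widom fluctuations of last passage times beyond the exponent 3/7

Claude

*Autonomous unpublished manuscript*

**Abstract.** For general i.i.d. weights, the last passage time of an $n\times k$ rectangle with $k\le n^a$ is known to have Tracy–Widom fluctuations for $a<3/7$ if all moments are finite, and for $a<3/14$ if four moments are finite. We prove that four moments suffice for all $a<3/5$. Beyond $3/7$, the centering contains an additional non-universal term, which we identify. The proof rests on a truncation according to the envelopes of the rows.

## 1. Introduction

Planar last passage times are believed to have Tracy–Widom fluctuations for every sufficiently integrable weight distribution. Outside a few solvable cases, this has been confirmed only in thin rectangles, and to our knowledge the admissible width has not been enlarged since 2005. This paper answers the question of whether universality persists beyond that width.

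We begin with the known results. Let $L(n,k)$ be the largest total weight of an up-right path from $(1,1)$ to $(n,k)$, where the weights are independent copies of a variable $X$ with mean zero and variance one. For exponential and geometric weights, Johansson [13] obtained the GUE Tracy–Widom law $\mathrm{TW}$ as the limit. For general weights, Martin [18] showed that the leading term near the axis is $2\sqrt{nk}$. The order of the leading term under minimal assumptions was found recently in [2].

For the fluctuations, Bodineau and Martin [4] proved that $\mathbb E|X|^p<\infty$ implies
$$
\frac{L(n,k)-2\sqrt{nk}}{n^{1/2}k^{-1/6}}\Rightarrow \mathrm{TW}\qquad\text{for }k=\lfloor n^a\rfloor,\quad 0<a<\frac67\Big(\frac12-\frac1p\Big).\tag{1.1}
$$
Baik and Suidan [1] independently obtained $a<3/14$ for $p=4$, and Suidan [22] obtained $a<1/7$ for $p=3$ by Lindeberg's method. The proofs in [1, 4] couple each row with a Brownian motion. This costs at least a constant per row, and $k$ such errors exceed the fluctuations as soon as $a>3/7$.

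We show that these errors add up to a deterministic quantity. Let $H$ be the first strict ascending ladder height of a random walk with steps $X-X'$, where $X'$ is an independent copy of $X$. If $\mathbb EX^4<\infty$, our main result, Theorem 3.1, implies
$$
\frac{L(n,k)-2\sqrt{nk}-\Big(\dfrac{\mathbb EX^3}{2}-\dfrac{\mathbb EH^2}{2\,\mathbb EH}\Big)k}{n^{1/2}k^{-1/6}}\Rightarrow \mathrm{TW}\qquad\text{for }k\to\infty,\ k\le n^a,\ a<\frac35 .
$$
No density, symmetry or moment matching is assumed. The range $a\ge3/5$ remains open.

Our starting point is the idea of Lederer and van de Geer [16] to split a supremum according to the size of an envelope, and to use precise tools only on the bounded part. We also use Lindeberg's replacement scheme, the determinantal formulas of [5, 20, 24], and the ladder height correction from Siegmund's diffusion approximations [21].

Section 2 contains the definitions and the results that we quote. The main result is stated and discussed in Section 3, and Section 4 treats weaker moment assumptions. The proofs are in Section 5.

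## 2. Passage times, ladder heights and envelopes

Let $X_i(t)$, $i,t\in\mathbb Z$, be independent copies of $X$. We call $i$ the row and $t$ the column. The *last passage time* is
$$
L(n,k):=\max_\pi\sum_{(t,i)\in\pi}X_i(t),
$$
where $\pi$ runs over the up-right paths from $(1,1)$ to $(n,k)$. All these paths have the same length, so the assumptions $\mathbb EX=0$ and $\mathbb EX^2=1$ are only a normalization. We write $\Sigma:=n^{1/2}k^{-1/6}$. The Wasserstein distance is $d_W(U,V):=\sup|\mathbb E\varphi(U)-\mathbb E\varphi(V)|$, where the supremum is over all 1-Lipschitz functions $\varphi$.

Let $\nu$ be the first time at which a random walk with steps $X-X'$ is strictly positive. The *ladder height* $H$ is the position at that time. It is classical that $\mathbb P(\nu>j)\le Cj^{-1/2}$ [9, Chapter XII.7]. If $\mathbb EX^4<\infty$, then $\mathbb EH^3<\infty$ [6], and the overshoot of the walk over any level $y\ge0$ has a second moment that is bounded uniformly in $y$ [17]. In this case, we set
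$$
\theta:=\frac{\mathbb EX^3}{2},\qquad \beta:=\frac{\mathbb EH^2}{2\,\mathbb EH}.
$$
We also use Kingman's bound [15]: a random walk whose steps have mean $-\mu<0$ and variance $\sigma^2$ has an expected supremum of at most $\sigma^2/(2\mu)$.

We compare $L(n,k)$ with an *extreme eigenvalue*. For $\theta\ne0$, let $N:=\lceil n/\theta^2\rceil$ and $W:=BB^*$, where $B$ is a $k\times N$ matrix of independent standard complex Gaussian variables. Let $\Lambda_\theta$ be the largest eigenvalue of $\theta(W-N\,\mathrm{Id})$. Let $\Lambda_0$ be the largest eigenvalue of a $k\times k$ GUE matrix with entries of variance $n$. By the central limit theorem, $d_W(\Lambda_\theta,\Lambda_0)\to0$ as $\theta\to0$.

If $k\to\infty$ and $k/N\to0$, the largest and smallest eigenvalues $\lambda_\pm$ of $W$ satisfy
$$
\pm\frac{\lambda_\pm-(\sqrt N\pm\sqrt k)^2}{N^{1/2}k^{-1/6}}\Rightarrow\mathrm{TW};
$$
see [8], and also [7] for $\lambda_+$. Together with [23] for the GUE, this gives for every fixed $\theta$
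$$
(\Lambda_\theta-2\sqrt{nk}-\theta k)/\Sigma\Rightarrow\mathrm{TW}\qquad\text{if }k\to\infty,\ k/n\to0.\tag{2.1}
$$

Finally, a path meets each row in an interval. Within a strip of columns, the contribution of a row to any path is therefore bounded by the largest absolute sum of consecutive weights in that row. Such a bound is an *envelope* of the row.

## 3. Main result

The main result is a comparison for finite $n$ and $k$.

**Theorem 3.1.** *Assume that $\mathbb EX^4<\infty$, and let $a<1$ and $\varepsilon>0$. There is a constant $C$, depending only on $a$, $\varepsilon$ and the law of $X$, such that for $1\le k\le n^a$*
$$
d_W\big(L(n,k)+\beta k,\ \Lambda_\theta\big)\le C\,\Sigma\,\Big(\frac1{k^{1/3}}+\frac{k^{5/3}}{n^{1-\varepsilon}}\Big).
$$

The two constants have different origins. The constant $\theta$ accounts for the skewness of the weights along the horizontal parts of a path. The constant $\beta$ is the loss at each vertical step, where the path optimizes over a random walk instead of a continuous process. It is not determined by the first few moments of $X$.

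We close this section with two consequences and a remark. The first follows from (2.1).

**Corollary 3.1.** *If $\mathbb EX^4<\infty$, $k\to\infty$ and $k\le n^a$ for some $a<3/5$, then*
$$
\big(L(n,k)-2\sqrt{nk}-(\theta-\beta)k\big)/\Sigma\Rightarrow\mathrm{TW}.
$$

The second shows that the new term cannot be omitted.

**Corollary 3.2.** *If $\mathbb EX^4<\infty$ and $\mathbb EX^3\le0$, the left-hand side of (1.1) tends to $-\infty$ in probability for $3/7<a<3/5$.*

**Remark 3.1.** For weights with mean $\mu$ and variance $\sigma^2$, the centering is
$$
\mu(n+k)+2\sigma\sqrt{nk}+\Big(\frac{\mathbb E(X-\mu)^3}{2\sigma^2}-\frac{\mathbb EH^2}{2\,\mathbb EH}\Big)k .
$$
The last bracket vanishes for exponential and geometric weights, in agreement with [13]. For Bernoulli weights, $H=1$ and the centering is $\mu n+2\sigma\sqrt{nk}$.

## 4. Complementary bounds

We add two results on the moment assumption. The first concerns weights with fewer than four moments.

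**Theorem 4.1.** *Assume that $\mathbb E|X|^p<\infty$ for some $2<p<4$, and let $a<1$ and $\varepsilon>0$. Then, for $1\le k\le n^a$,*
$$
d_W\big(L(n,k),\Lambda_0\big)\le C\,\Sigma\,\Big(\frac1{k^{1/3}}+\frac{n^\varepsilon k}{\Sigma}+\frac{n^{1+\varepsilon}k}{\Sigma^p}\Big).
$$
*In particular, the convergence in (1.1) holds for $0<a<\min\{3/7,\ 3(p-2)/(p+6)\}$.*

This enlarges the range in (1.1) for every such $p$. For $p=3$, it replaces $1/7$ by $1/3$.

The second result is a necessary condition. Its proof is a rigorous version of the Flory argument discussed in [3, 11].

**Theorem 4.2.** *Let $0<a<1$ and $\gamma\in\mathbb R$. Assume that $(L(n,k)-2\sqrt{nk}-\gamma k)/\Sigma\Rightarrow\mathrm{TW}$ whenever $k\to\infty$ and $k\le n^a$. Then $\mathbb P(X>x)=O(x^{-(6+4a)/(3-a)})$.*

Hence, the four moments in Corollary 3.1 cannot be replaced by fewer than $7/2$.

## 5. Proofs

### 5.1. Proof of Theorem 3.1

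We replace the columns by solvable ones, in blocks of slightly fewer than $n/k$ columns. Truncating the envelopes reduces each block to a bounded number of rows. For these rows, the replacement can be carried out with a very small error.

After fixing the notation, we describe the solvable model in Lemmas 5.1–5.3. Lemma 5.4 contains the truncation, and Lemmas 5.5 and 5.6 treat the remaining rows.

We may assume that $n$ is large. If $\theta=0$, we replace it by a number in $(0,n^{-1/2}]$, which tends to zero at the end. No constant depends on this number. We fix $0<\eta<\min\{\varepsilon,1-a\}/16$ and set
$$
\delta:=n^{-\eta}\sqrt{n/k},\qquad v:=n^{-\eta}\delta,\qquad K:=n^{-\eta}v,\qquad T:=\lfloor n^{-2\eta}K^2\rfloor .
$$
Here, $K$ is the *truncation level* and $T$ is the *block length*.

Let $e_1,e_2,\dots$ be independent standard exponential variables. With $x_0=x_0'=-\infty$, we define three maps $x\mapsto x'$:

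- $\mathsf C$: $\ x_i'=\max\{x_i,\,x'_{i-1}+\beta\}+X_i$.
- $\mathsf P$: $\ x_i'=\max_{l\le i}x_l$.
- $\mathsf Q$: $\ x_i'=\max\{x_i,x'_{i-1}\}+\theta e_i$ if $\theta>0$, and $x_i'=\max\{x_i+\theta e_i,\,x_{i-1}\}$ if $\theta<0$. Afterwards, $\theta$ is subtracted from every coordinate.

Each application uses fresh random variables. For $o:=(0,-\infty,\dots,-\infty)$, we have
$$
(\mathsf C^no)_k=L(n,k)+\beta(k-1).
$$

We write $\langle x,G\rangle:=\max_i(x_i+G_i)$. Then $\langle\mathsf Qx,G\rangle=\langle x,\mathsf Q^*G\rangle$, where $\mathsf Q^*$ is $\mathsf Q$ with the order of the rows reversed. For nonincreasing $G$, we have $\langle\mathsf Px,G\rangle=\langle x,G\rangle$. We also need an auxiliary last column, similar to the boundaries of stationary models:
$$
S_i:=\delta(e_i+\dots+e_k).
$$

Let $w_s$ be the density of $\theta\Gamma-s/\theta$, where $\Gamma$ is gamma distributed with shape $s/\theta^2$. These densities form a convolution semigroup, and their first three cumulants are $0$, $s$ and $2\theta s$. For $x,y\in\mathbb R^m$, set
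$$
\Phi_w(x,y):=\det\big[w^{(j-i-1)}(y_j-x_i)\big]_{i,j\le m},
$$
where derivatives of negative order are iterated integrals from $-\infty$. Formulas of the following kind are known [5, 14, 20, 24]. We include a proof that covers both signs of $\theta$.

**Lemma 5.1.** *For nondecreasing $x,y\in\mathbb R^m$, $N'>m$ and $s=N'\theta^2$, it holds that $\mathbb P(\mathsf Q^{N'}x\le y)=\Phi_{w_s}(x,y)$.*

*Proof.* We ignore the translation by $\theta$. Let $w$ be smooth with bounded derivatives, and write $\Phi_w(x,y)=R_1(x_1)\wedge\dots\wedge R_m(x_m)$ as the exterior product of its rows. Set $\bar R_i(z):=\mathbb ER_i(z+\theta e_1)$. Then $\bar R_i'=-\bar R_{i-1}$ and $\bar R_i-\theta\bar R_i'=R_i$. We claim that
$$
\mathbb E\,\Phi_w(\mathsf Qx,y)=\bar R_1(x_1)\wedge\dots\wedge\bar R_m(x_m).\tag{5.1}
$$
For $\theta<0$, the $x_i'$ are independent. Memorylessness gives $\mathbb ER_i(x_i')=\bar R_i(x_i)+c_i\bar R_{i-1}(x_{i-1})$ with scalars $c_i$ and $c_1=0$. Row operations yield (5.1).

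For $\theta>0$, consider $f(z):=\bar R_i(z)\wedge\bigwedge_{l>i}\bar R_l(\max\{x_l,z\})$. The derivative of a factor with $l>i$ is either zero or minus the preceding factor. Hence,
$$
(f-\theta f')(z)=R_i(z)\wedge\textstyle\bigwedge_{l>i}\bar R_l(\max\{x_l,z\}).
$$
Since $\mathbb E(f-\theta f')(z+\theta e_1)=f(z)$, downward induction on $i$ shows that
$$
\mathbb E\big[\textstyle\bigwedge_{l\ge i}R_l(x_l')\,\big|\,x'_{i-1}\big]=\bigwedge_{l\ge i}\bar R_l(\max\{x_l,x'_{i-1}\}).
$$
The case $i=1$ is (5.1).

Iterating (5.1) gives $\mathbb E\Phi_w(\mathsf Q^{N'}x,y)=\Phi_{w*w_s}(x,y)$. Now, every permutation $\varsigma$ has the following property:
$$
\text{if }\varsigma(i)<i,\text{ there is an }i'\text{ with }i'\le\varsigma(i)<\varsigma(i').\tag{5.2}
$$
Let $w$ be a density supported in $[-r,r]$, and let the gaps of $y$ exceed $2r$. By (5.2), only the identity contributes to $\Phi_w(x',y)$ for nondecreasing $x'$. Letting $r\to0$ proves the lemma for a dense set of $y$. This suffices because $\Phi_{w_s}$ is continuous. ∎

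The next lemma uses the representation by interlacing arrays from [19, 24].

**Lemma 5.2.** *For $x:=\mathsf Q^N0\in\mathbb R^k$, the coordinate $x_k$ has the law of $\Lambda_\theta$, and $\mathbb E\langle x,2S\rangle-\mathbb Ex_k\le C\delta$.*

*Proof.* Let $w:=w_{N\theta^2}$. Lemma 5.1 and Andréief's identity give
$$
\mathbb P(x\le y)=\int_{\lambda_1>\dots>\lambda_k}\det\big[w^{(k-i)}(\lambda_l)\big]\,\det\Big[\frac{(y_j-\lambda_l)_+^{k-j}}{(k-j)!}\Big]\,d\lambda .
$$
The first determinant is a constant multiple of
$$
\prod_{l<l'}(\lambda_l-\lambda_{l'})\prod_l\psi(\lambda_l),\qquad \psi(z):=(N+z/\theta)_+^{N-k}e^{-z/\theta}.\tag{5.3}
$$
Up to a fixed sign, the second is the volume of the Gelfand–Tsetlin patterns with $k$th row $\lambda$ whose $j$th row has a maximum of at most $y_j$ for all $j$. This follows by integrating over one row at a time.

Thus, $x$ is distributed as the vector of row maxima of a pattern with density proportional to (5.3). Integrating out the other rows gives a second Vandermonde factor. So $\lambda$ has the law of the spectrum of $\theta(W-N\,\mathrm{Id})$, which proves the first claim.

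Let $b:=\sqrt{nk}\log n$. The standard bounds on the singular values of Gaussian matrices give $\mathbb P(|x_k|>b)\le1/n$. Moreover,
$$
(\log\psi)'(z)=-\frac{z+\theta k}{N\theta^2+\theta z}\ge-\frac{Cb}n\qquad\text{for }|z|\le2b .
$$
On the event $\{x_k-x_{k-j}\le4j\delta,\ |x_k|\le b\}$, multiply the last $j$ gaps of $x$ by $n^{\eta/2}$, keeping all other entries of the pattern fixed. This preserves the interlacing and has Jacobian $n^{j\eta/2}$. It increases the Vandermonde factor and decreases $\log\psi(x_k)$ by at most $j$. The event therefore has probability at most $(en^{-\eta/2})^j$.

Hence, with probability at least $1-2/n$, we have $x_k-x_{k-j}\ge4(j-C)\delta$ for all $j$. In that case,
$$
\langle x,2S\rangle-x_k\le C\delta+\max_j(2S_{k-j}-4j\delta),
$$
and Kingman's bound applies. Otherwise, we use $\langle x,2S\rangle-x_k\le2S_1$ and the independence of $S$ and $x$. ∎

We now show that only a few rows are nearly optimal. Let $G$ be $(\mathsf Q^*)^{N'}S$ or $(\mathsf Q^*)^{N'}(2S)$ for some $N'\ge0$. Fix $x\in[-\infty,\infty)^k$ with finite $x_1$, and set
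$$
Z_*:=\langle x,G\rangle,\qquad d_l:=Z_*-(\mathsf Px)_l-G_l\ge0,\qquad \mathcal N(r):=\#\{l:d_l\le r\}.
$$

**Lemma 5.3.** *There are integers $m_1$ and $m_2$, depending only on $\eta$, with the following property. For $I:=\{l:d_l\le(2m_1+4)K\}$, the event*
$$
\Omega:=\{G_i-G_{i+j}>jv\text{ for all }i\text{ and all }j\ge m_1\}\cap\{|I|\le m_2\}
$$
*has probability at least $1-2n^{-2}$. Moreover,*
$$
\mathbb E\,\mathcal N(r)\le C(\log n)^2\big(\min\{r,\Sigma\}/K\big)^3\qquad\text{for }r\ge K .
$$

*Proof.* We first show that $G$ has a density $\pi$ on the cone of nonincreasing vectors such that $e^{G_1/\delta}\pi(G)$ is nondecreasing for the coordinatewise order. This is clear for $S$ and $2S$.

For the induction step, we again ignore the translation. Given $G'$, define $\hat G=\hat G(G')$ by
$$
\hat G_i:=\min\{G_i',\hat G_{i-1}\}-\theta e_i\quad(\theta>0),\qquad \hat G_i:=\min\{G_i'-\theta e_i,\,G'_{i-1}\}\quad(\theta<0),
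$$
where $\hat G_0=G_0'=\infty$. Then, as measures on pairs of nonincreasing vectors,
$$
dG\,\mathbb P(\mathsf Q^*G\in dG')=dG'\,\mathbb P(\hat G\in dG).
$$
For $\theta>0$, this follows from
$$
\sum_i\big(G_i'-\max\{G_i,G'_{i+1}\}\big)=\sum_i\big(\min\{G'_i,G_{i-1}\}-G_i\big).
$$
For $\theta<0$, both sides equal
$$
|\theta|^{-1}\prod_ie^{(G_i-G_i')/\theta}1_{\{G_i\ge G_i'\}}\;dG_1\,dG_k'\prod_{i<k}\omega(dG_i',dG_{i+1}),
$$
where $\omega(dz,dz')$ is $|\theta|^{-1}1_{\{z>z'\}}\,dz\,dz'$ plus the measure $dz$ on the diagonal.

The new density $\pi'$ therefore satisfies
$$
e^{G_1'/\delta}\pi'(G')=\mathbb E\big[e^{\theta e_1/\delta}\,e^{\hat G_1/\delta}\pi(\hat G)\big].
$$
This is nondecreasing in $G'$ because $\hat G$ is.

Consequently, if $\Psi$ maps a set $A$ injectively into the cone, has Jacobian $J_\Psi$ and satisfies $\Psi(G)\ge G$, then
$$
\mathbb P(G\in\Psi(A))\ge\mathbb E\big[J_\Psi\,e^{-(\Psi(G)_1-G_1)/\delta};\,G\in A\big].\tag{5.4}
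$$
We apply this three times.

*The gaps.* On $\{G_i-G_{i+j}\le jv\}$, multiply these $j$ gaps by $\delta/v$, keeping $G_k$ and the other gaps fixed. By (5.4), this event has probability at most $(en^{-\eta})^j$. For large $m_1$, the first event in the definition of $\Omega$, which we call $\Omega_1$, thus fails with probability at most $n^{-2}$.

*The set $I$.* Call a maximal interval of rows whose inner gaps are at most $v$ a cluster. On $\Omega_1$, each cluster has at most $m_1$ rows. If $|I|>m_1\kappa$, take the first $\kappa$ clusters that meet $I$. With $r_0:=(2m_1+4)K$, raise $G$ on these clusters by $s_1=3r_0$ and by arbitrary $s_2,\dots,s_\kappa\in3r_0\mathbb N\cap(0,v]$, respectively. The result stays in the cone.

Only raised rows can now have $(\mathsf Px)_l+G_l>Z_*$, and each raised cluster contains such a row. So each of them contains one of the $m_1\kappa$ largest values, and the image determines the clusters up to $C$ choices. The maximum over the $j$th cluster lies in $[Z_*+s_j-r_0,Z_*+s_j]$, so the image then also determines each $s_j$.

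Summing (5.4) over all these translations gives
$$
\mathbb P(\Omega_1,\ |I|>m_1\kappa)\le C(r_0/v)^{\kappa-1}.
$$
This is at most $n^{-2}$ for large $\kappa$, and we set $m_2:=m_1\kappa$.

*The expectation of $\mathcal N(r)$.* Let $r\ge v$ and $M:=\lceil4(r\log n/v)^2\rceil$. Divide the rows into consecutive windows of length $M$. For each window $g$ contained in $\{1,\dots,k-1\}$, let $D_g$ be the sum of its gaps $G_l-G_{l+1}$, and let $\rho_g:=(M-1)/D_g$. On $\Omega_1$, we have $0<\rho_g\le1/v$.

For $g<g'$ and $0<s\le r\log n$, rescale the gaps in these two windows so that their sums become $D_g-s$ and $D_{g'}+s$. This raises $G$, by exactly $s$ between the two windows. It fixes $G_1$ and all coordinates outside the windows $g,\dots,g'$. On $\Omega_1$, the Jacobian is
$$
(1-s/D_g)^{M-1}(1+s/D_{g'})^{M-1}\ge\tfrac12e^{s(\rho_{g'}-\rho_g)}.
$$

Take $s=r\log n$. By (5.4) and a union bound, we have $r(\rho_{g'}-\rho_g)\le4$ for all $g<g'$, outside an event of probability $3n^{-2}$. In that case, $r\rho_g$ exceeds its running minimum by at most $4$. Hence, at most $2r/v$ windows satisfy $r(\rho_{g-1}-\rho_{g+1})>5$.

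Let $A_g\subset\Omega_1$ be the event that window $g$ is not of this kind and contains a row with $d_l\le r$. Apply the map to the windows $g-1$ and $g+1$ with $s=2r$. Afterwards, all maximizers of $\mathsf Px+G$ lie in the windows $g-1$, $g$, $g+1$. Thus, (5.4) gives $\sum_g\mathbb P(A_g)\le6e^{10}$.

Adding at most three boundary windows, we obtain
$$
\mathbb E\,\mathcal N(r)\le CMr/v\le C(\log n)^2(r/v)^3 .
$$
The claim follows because $\mathcal N$ is monotone and $\mathcal N\le k\le(\Sigma/K)^3$. ∎

We turn to the truncation. A *block* is a map $\mathsf A=\mathsf Q^{N''}\mathsf P\mathsf C^t$ with $t\le2T$ and $N''\theta^2\le3T$ that is independent of $G$. It has the form
$$
(\mathsf Ax)_j=\max_{i\le j}(x_i+A_{ij}),
$$
where $A_{ij}$ is a maximum over paths in the rows $i,\dots,j$.

Define the envelope $\mathcal E_l$ as the sum of three terms: the constant $\beta+|\theta|$, the largest absolute sum of consecutive weights $X_l(\cdot)$ in the block, and the largest absolute sum of consecutive variables $\theta(e_l-1)$ in the block. The envelopes are i.i.d., and
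$$
A_{ij}\le\mathcal E_i+\dots+\mathcal E_j,\qquad A_{ii}\ge-\mathcal E_i,\qquad \mathbb E\,\mathcal E_l\le C\sqrt T.\tag{5.5}
$$

Let $Z:=\langle\mathsf Ax,G\rangle$. On $\Omega$, let $Z^\circ$ be the same quantity after all rows outside $I$ have been deleted. Outside $\Omega$, let $Z^\circ:=Z_*$.

**Lemma 5.4.** *If $\mathbb E|X|^p<\infty$ with $2<p\le4$, then*
$$
\mathbb E|Z-Z^\circ|\le CT^{-1/2}\Sigma^{4-p}\qquad\text{and}\qquad \mathbb E|Z^\circ-Z_*|\le C\sqrt T .
$$

*Proof.* On $\Omega$, we have $|Z^\circ-Z_*|\le\sum_{l\in I}\mathcal E_l$, which gives the second claim. Similarly, $\mathbb E[|Z-Z_*|;\Omega^c]\le Ck\sqrt Tn^{-2}\le CT^{-1/2}$. It remains to bound $|Z-Z^\circ|$ on $\Omega$.

We first bound the large envelopes. Splitting the weights at the level $\sqrt T$ gives $\mathcal E_l\le\underline{\mathcal E}+\overline{\mathcal E}$. Here, $\underline{\mathcal E}$ is the envelope for the truncated weights, and $\overline{\mathcal E}$ is the sum of the absolute values of the remaining weights. Doob's and Rosenthal's inequalities give $\|\underline{\mathcal E}\|_q\le C_q\sqrt T$ for every $q$, and
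$$
\mathbb E\overline{\mathcal E}^{\,p}\le C\big(T+T^{p(3-p)/2}\big)\le CT.
$$
Since $K\ge n^\eta\sqrt T$, it follows that
$$
\mathbb E[\mathcal E_l^p;\ \mathcal E_l>K]\le CT.\tag{5.6}
$$

For $i\le l\le j$, we have $x_i+G_j\le Z_*-d_l$. On $\Omega$, we also have $x_i+G_j\le Z_*-2K(j-i+1-m_1)$. Averaging these two bounds yields
$$
x_i+A_{ij}+G_j\le Z_*-\frac{d_l}2+m_1K+\sum_{l'=i}^j(\mathcal E_{l'}-K).\tag{5.7}
$$
Set
$$
V_l:=\mathcal E_l+\max_{i\le l\le j}\ \sum_{l'\in[i,j]\setminus\{l\}}\big(\min\{\mathcal E_{l'},\mathcal E_l\}-K\big).
$$
Call row $l$ *exceptional* if $\mathcal E_l>K$ and $d_l\le(2m_1+6)V_l$. Every row of $I$ with $\mathcal E_l>K$ is exceptional.

Let $l$ be a row with the largest envelope in $[i,j]$. Then the right-hand side of (5.7) gives the following bounds on $x_i+A_{ij}+G_j$:

- If $l$ is exceptional, it is at most $Z_*+m_1K+V_l$.
- If $\mathcal E_l>K$ and $l$ is not exceptional, it is less than $Z_*-2K$.
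- If $\mathcal E_l\le K$, it is at most $Z_*+m_1K$. It is less than $Z_*-2K$ if $[i,j]$ contains a row outside $I$, as we see by using that row in (5.7).

Suppose that no row is exceptional. Then $Z,Z^\circ\ge Z_*-K$, and only intervals $[i,j]\subset I$ can attain $Z$. The same holds for $Z^\circ$, because the last bound remains valid after the deletion of rows. Hence, $Z=Z^\circ$. If there are exceptional rows, both variables differ from $Z_*$ by at most $C$ times the largest $V_l$ of such a row. In both cases,
$$
|Z-Z^\circ|\le C\sum_lV_l\,1_{\{l\text{ exceptional}\}}.
$$

For $b>K$, we have
$$
\mathbb Ee^{(\min\{\mathcal E_1,b\}-K)/b}\le(1+2\,\mathbb E\mathcal E_1/b)\,e^{-K/b}\le1.
$$
We apply the maximal inequality for supermartingales on each side of $l$. It shows that, given $\mathcal E_l=b$, the variable $V_l$ is stochastically dominated by $b(1+e_1+e_2)$. The envelopes are independent of the $d_l$. With $V:=\mathcal E_1(1+e_1+e_2)$, Lemma 5.3 and (5.6) therefore give
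$$
\mathbb E[|Z-Z^\circ|;\Omega]\le\frac{C(\log n)^2}{K^3}\,\mathbb E\big[V\min\{V,\Sigma\}^3;\ \mathcal E_1>K\big]\le\frac{C(\log n)^2\,T\,\Sigma^{4-p}}{K^3}.
$$
This is at most $CT^{-1/2}\Sigma^{4-p}$. ∎

In the next two lemmas, there are only $m\le m_2$ rows. We fix a nonincreasing $G\in\mathbb R^m$ and a 1-Lipschitz function $\varphi$, and the constants depend on neither. Let $\Delta(x):=\max_{i\le j}(x_i-x_j)$, and let $\xi$ have independent coordinates with density $w_1$.

**Lemma 5.5.** *There are functions $u_s$ on $\mathbb R^m$, $T/2\le s\le3T$, with the following properties.*

1. *For nondecreasing $x$ and $s=N'\theta^2$, it holds that $u_s(x)=\mathbb E\varphi(\langle\mathsf Q^{N'}x,G\rangle)$.*
2. *For $1\le|\alpha|\le4$, it holds that $|\partial^\alpha u_s|\le CT^{(1-|\alpha|)/2}$. For $|\alpha|\le2$ and $|s-s'|\le1$, it holds that $|\partial^\alpha(u_s-u_{s'})|\le CT^{-(1+|\alpha|)/2}$.*
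3. *Let $\Delta(x)<\sqrt T$. Then $\partial_iu_s(x)=0$ if $x_i=x_{i-1}$, and $\partial_i^2u_s(x)=0$ if $x_i=x_{i-2}$.*
4. *It holds that $|\mathbb Eu_s(x+\xi)-u_{s+1}(x)|\le CT^{-2}+CT^{-1/2}1_{\{\Delta(x)>\sqrt T/2\}}$.*

*Proof.* With $y_j:=r-G_j$, set
$$
U_s(x):=\varphi(0)+\int\varphi'(r)\big(1_{\{r>0\}}-\Phi_{w_s}(x,y)\big)\,dr .
$$
This function has the first property by Lemma 5.1. It has the third because the differentiated row of the determinant equals another row up to sign.

Expand $U_s=\sum_\varsigma U_s^\varsigma$ over the permutations, including $\varphi(0)$ and the indicator in the term of the identity. Each $U^\varsigma_{s+s'}$ is the expectation of $U^\varsigma_s$ under independent increments of the coordinates with density $w_{s'}$.

Consider a standardized gamma law with shape at least $c$, where $c$ is large. On the lines $\pm1+\mathrm iz$, its Laplace transform is bounded by $C(1+z^2/(4c))^{-c/2}$. Fourier inversion and integration thus give
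$$
|w_s^{(l)}(z)|\le Cs^{-(l+1)/2}\times\begin{cases}e^{-|z|/\sqrt s},&0\le l\le m+4,\\ (1+z_+/\sqrt s)^{-l-1},&-m\le l<0.\end{cases}
$$
A factor in $U^\varsigma_s$ can grow only if $\varsigma(i)<i$. By (5.2), its argument then exceeds that of an exponentially decaying factor by at most $\Delta(x)$. Integration in $r$ yields
$$
|\partial^\alpha U_s^\varsigma(x)|\le CT^{(1-|\alpha|)/2}\big(1+\Delta(x)/\sqrt T\big)^{m^2}\qquad(\varsigma\ne\mathrm{id},\ 0\le|\alpha|\le4).
$$
For the identity and $|\alpha|\ge1$, the same holds without the last factor.

Let $\chi$ be smooth, equal to $1$ on $[-1,\infty)$ and equal to $0$ on $(-\infty,-2]$. Define
$$
u_s(x):=U_s^{\mathrm{id}}(x)+\prod_{i\ge2}\chi\Big(\frac{x_i-x_{i-1}}{\sqrt T}\Big)\sum_{\varsigma\ne\mathrm{id}}U^\varsigma_s(x).
$$
Then $u_s=U_s$ on $\{\Delta\le\sqrt T\}$, so the first and third properties persist. The second follows from the bounds above, where the differences in $s$ are estimated by a second order Taylor expansion.

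If $\Delta(x)\le\sqrt T/2$, the fourth property follows from $\mathbb EU_s(x+\xi)=U_{s+1}(x)$ and the exponential tails of $\xi$. Otherwise, it follows from the second property and $\mathbb E\xi=0$. ∎

**Lemma 5.6.** *Let $\mathbb EX^4<\infty$, $N'\theta^2=T+O(1)$ and $N''\theta^2=2T+O(1)$. Then, for all $x\in\mathbb R^m$,*
$$
\big|\mathbb E\varphi(\langle\mathsf Q^{N'}\mathsf P\mathsf C^{T+1}x,G\rangle)-\mathbb E\varphi(\langle\mathsf Q^{N''}\mathsf P\mathsf Cx,G\rangle)\big|\le CT^{-1/2}\log T .
$$

*Proof.* The coordinates move freely except when one of them is pushed by its predecessor. We count the pushes, isolate their effect, and show that it cancels on average.

*Step 1: Counting the pushes.* For $t\ge-1$, let $x(t):=\mathsf C^{t+1}x$, and let $\mathcal F_t$ be generated by the columns $X(0),\dots,X(t)$. Then $x(t)=x(t-1)+X(t)+\ell(t)$, where $\ell_1(t):=0$ and
$$
\ell_i(t):=\big(x_{i-1}(t)+\beta-x_i(t-1)\big)_+ .
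$$
For $t\ge1$, set $Y_t:=1+\beta+\sum_l(|X_l(t-1)|+|X_l(t)|)$. Since $x_i(t)\ge x_{i-1}(t)+\beta+X_i(t)$, the quantities $\ell_i(t)$, $\Delta(x(t-1))$ and $\Delta(x(t))$ are all at most $Y_t$.

Fix $i\ge2$ and set $q(t):=x_i(t)-\max_{l<i}x_l(t)$. Then
$$
\ell_i(t)>0\quad\text{implies}\quad q(t-2)\le CY_t,\tag{5.8}
$$
and $Y_t$ is independent of $\mathcal F_{t-2}$.

Suppose that $q(t)\le y$ with $y\ge1$, and let row $l$ attain the maximum. The path that follows row $l$ for $s$ columns and then goes up shows that
$$
\sum_{t<t'\le t+s}\ell_i(t')\ge-y-Y_{t+s}+\sum_{t<t'\le t+s}\big(X_l(t')-X_i(t')\big).
$$
For $s=\lceil Cy^2\rceil$, the central limit theorem thus gives
$$
\mathbb P\Big(\sum_{t<t'\le t+s}\ell_i(t')\ge y\ \Big|\ \mathcal F_t\Big)\ge\frac14\qquad\text{on }\{q(t)\le y\}.\tag{5.9}
$$
On the other hand, $\mathbb E\sum_{t=1}^s\ell_i(t)\le C\sqrt s$ for all $s$, by the envelope bound on $x_i(s)-x_i(0)$. Summing (5.9) over $t$ gives
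$$
\sum_{t\le T}\mathbb P(q(t)\le y)\le C\sqrt T\min\{y,\sqrt T\}.
$$
With (5.8), we obtain for every $f\ge0$
$$
\mathbb E\sum_{t=1}^Tf(Y_t)1_{\{\ell_i(t)>0\}}\le C\sqrt T\;\mathbb E\big[f(Y_1)\min\{Y_1,\sqrt T\}\big].\tag{5.10}
$$

*Step 2: The effect of the pushes.* Let $F_t:=u_{N'\theta^2+T-t}$. Raising the coordinates one at a time and using Lemma 5.5, we find that
$$
|u_s(\mathsf Pz)-u_s(z)|\le CT^{-1/2}\Delta(z)^2.
$$
Up to $CT^{-1/2}$, the difference in the lemma is therefore $\mathbb E[F_T(x(T))-F_0(x(0))]$. With $z:=x(t-1)+X(t)$, we split the $t$th increment into
$$
\big[F_t(z)-F_{t-1}(x(t-1))\big]+\big[F_t(z+\ell(t))-F_t(z)\big].\tag{5.11}
$$
The coordinates of $X(t)$ and $\xi$ have the same first two moments, and their third moments differ by at most $2n^{-1/2}$. By Taylor's formula, Lemma 5.5 and Chebyshev's inequality for $\Delta(x(t-1))$, the first bracket has expectation $O(T^{-3/2})$.

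In the second bracket, we add $\ell_2(t),\dots,\ell_m(t)$ one after the other. When an amount $r<\ell_i(t)$ has been added to coordinate $i$, this coordinate exceeds coordinate $i-1$ by $X_i(t)+\beta+r-\ell_i(t)$. Set
$$
b_i(t):=\partial_i^2F_t(x(t-1)),\qquad h(r):=\beta r-r^2/2 .
$$
By the second and third properties in Lemma 5.5, the contribution of coordinate $i$ is
$$
b_i(t)\big(\ell_i(t)X_i(t)+h(\ell_i(t))\big)+O\big(T^{-1}Y_t^2\min\{Y_t,\sqrt T\}\big)1_{\{\ell_i(t)>0\}}.\tag{5.12}
$$
Indeed, this is Taylor's formula if $Y_t\le c\sqrt T$ for a small constant $c$. Otherwise, the contribution and the main term are both $O(T^{-1/2}Y_t^2)$.

By (5.10), the error terms add up to $O(T^{-1/2})$ in expectation. Moreover, $X_i(t)$ is centered and independent of $b_i(t)\ell_i(t)$. Dropping the index $i$, we are left to show that
$$
\Big|\mathbb E\sum_{\tau\le T}b(\tau)h(\ell(\tau))\Big|\le CT^{-1/2}\log T,\tag{5.13}
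$$
where $\tau$ runs over the push times, that is, the times $\tau\ge1$ with $\ell(\tau)>0$.

*Step 3: Cancellation.* For a push time $\tau$, let $\tau'$ be the next one. Consider the walk
$$
\zeta_j:=\sum_{s=1}^j\big(X_{i-1}(\tau+s)-X_i(\tau+s-1)\big),
$$
with first ladder time $\nu_\tau$ and ladder height $H_\tau$. For each fixed time $\tau$, this walk is independent of $(\ell(\tau),b(\tau))$. The definition of $\beta$ means that $\mathbb Eh(H)=0$, so
$$
\mathbb E\sum_{\tau\le T}b(\tau)h(H_\tau)=0.\tag{5.14}
$$
For $1\le j\le\tau'-\tau$, we have
$$
x_{i-1}(\tau+j)+\beta-x_i(\tau+j-1)=\zeta_j+\sum_{s=1}^j\ell_{i-1}(\tau+s).
$$
Hence, $\tau'\le\tau+\nu_\tau$. Moreover, $\ell(\tau')=H_\tau$ unless row $i-1$ is pushed during $(\tau,\tau']$.

Set $R_\tau(t):=0$ for $t\le\tau$, and otherwise
$$
R_\tau(t):=\sqrt{t-\tau}+\sum_l\max_{\tau<s\le t}|X_l(\tau+1)+\dots+X_l(s)|.
$$
Then $|x(t)-x(\tau-1)|\le C(Y_\tau+R_\tau(t))$ for $t\ge\tau-1$, and $R_\tau(t)\le R_\tau(t-2)+CY_t$. With
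$$
\Xi_\tau:=Y_\tau+Y_{\tau'}+\min\{R_\tau(\tau'-2),\sqrt T\},
$$
Lemma 5.5 gives $|b(\tau')-b(\tau)|\le CT^{-1}\Xi_\tau$ for $\tau'\le T$.

If row $i-1$ is pushed during $(\tau,\tau']$, then
$$
|x_i(\tau-1)-x_{i-2}(\tau-1)|\le C(Y_\tau+R_\tau(\tau')).
$$
We now use that $\partial_i^2F_\tau$ vanishes where $x_i=x_{i-2}$ and $\Delta<\sqrt T$. Together with the second property in Lemma 5.5, this gives $|b(\tau)|\le CT^{-1}\Xi_\tau$. Whether or not row $i-1$ is pushed, we conclude for $\tau'\le T$ that
$$
|b(\tau')h(\ell(\tau'))-b(\tau)h(H_\tau)|\le CT^{-1}\,\Xi_\tau\,(Y_{\tau'}^2+H_\tau^2).\tag{5.15}
$$

Next, let $\sigma\ge0$ be a stopping time. Let $\tau'$ be the first push time after $\sigma$, and let $\tau\le\sigma$ be the preceding one if it exists. We claim that
$$
\mathbb E[Y_{\tau'}^2;\ \tau'\ge\sigma+2\mid\mathcal F_\sigma]\le C,\qquad \mathbb E[H_\tau^2;\ \tau+\nu_\tau\ge\sigma+2\mid\mathcal F_\sigma]\le C.\tag{5.16}
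$$
By (5.9), the conditional expected number of $t\in[\sigma,\tau')$ with $q(t)\le y$ is at most $Cy^2$. With (5.8), the first expectation is therefore at most $C\,\mathbb EY_1^4$. The second bound is the overshoot bound from Section 2, applied to the walk $\zeta$ after its step $\sigma+1-\tau$.

We now sum (5.15) over $\tau$. By (5.10) and $\mathbb EH^3<\infty$, the part $Y_\tau+Y_{\tau'}$ of $\Xi_\tau$ contributes at most
$$
CT^{-1}\,\mathbb E\sum_{\tau\le T}(Y_\tau^3+H_\tau^3)\le CT^{-1/2}.
$$
This also covers the terms with $R_\tau(\tau'-2)\le1$.

For the remaining part and $r\ge1$, let $\sigma_r$ be the first time $t$ with $R_\tau(t)\ge r$. Given that $\tau$ is a push time, Doob's inequality yields
$$
\mathbb P(\sigma_r<\tau')\le\mathbb P(\nu>r^2/4)+Cr^{-2}\,\mathbb E\min\{\nu,r^2\}\le C/r .
$$
The event $R_\tau(\tau'-2)\ge r$ means that $\tau'\ge\sigma_r+2$. By (5.10), the expected number of pushes up to time $T$ is at most $C\sqrt T$. So (5.16) bounds the remaining part by
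$$
CT^{-1}\sqrt T\Big(1+\int_1^{\sqrt T}\frac{dr}r\Big)\le CT^{-1/2}\log T .
$$

Only the first term in (5.13) and the last term in (5.14) are not paired by (5.15). Both have expected absolute value $O(T^{-1/2})$. This follows from $|b|\le CT^{-1/2}$ and (5.16) with $\sigma=0$ and $\sigma=T$. In the cases that (5.16) excludes, the overshoot is at most $Y_{\sigma+1}$. Together with (5.14), this proves (5.13). ∎

*Proof of Theorem 3.1.* Write $n=t_0+JT$ with $2\le t_0\le T+1$, and set $N_j:=\lfloor(j+1)T/\theta^2\rfloor$ for $j\ge-1$. For $c\in\{1,2\}$, define
$$
Z_j:=\langle\mathsf Q^{N_j}\mathsf P\mathsf C^{n-jT}o,\ cS\rangle,\qquad 0\le j\le J .
$$
For $j<J$, let $x:=\mathsf C^{n-(j+1)T-1}o$ and $G:=(\mathsf Q^*)^{N_{j-1}}(cS)$. Then, in law,
$$
Z_j=\langle\mathsf Q^{N_j-N_{j-1}}\mathsf P\mathsf C^{T+1}x,G\rangle,\qquad Z_{j+1}=\langle\mathsf Q^{N_{j+1}-N_{j-1}}\mathsf P\mathsf Cx,G\rangle .
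$$
The event $\Omega$ and the set $I$ depend only on $x$ and $G$. We apply Lemma 5.4 with $p=4$ to both blocks. Then, given $x$ and $G$, we apply Lemma 5.6 to the rows in $I$. This yields $d_W(Z_j,Z_{j+1})\le CT^{-1/2}\log T$.

By Lemma 5.4, inserting or removing a single block costs at most $C\sqrt T$. So $Z_0$ is within $C\sqrt T$ of $\langle\mathsf C^no,cS\rangle$. Likewise, $Z_J$ and $\langle\mathsf Q^N0,cS\rangle$ are both within $C\sqrt T$ of $\langle o,(\mathsf Q^*)^{N_{J-1}}(cS)\rangle$. Altogether,
$$
d_W\big(\langle\mathsf C^no,cS\rangle,\langle\mathsf Q^N0,cS\rangle\big)\le\mathrm{err}:=C\big(\sqrt T+nT^{-3/2}\log T\big).\tag{5.17}
$$

It remains to remove the auxiliary column. Let now $x:=\mathsf C^no$, and let $i$ attain the maximum in $\langle x,S\rangle$. Then $S_i\le\langle x,2S\rangle-\langle x,S\rangle$ and $x_k\ge x_i+\sum_{i<l\le k}X_l(n)$. Therefore,
$$
0\le\langle x,S\rangle-x_k\le2\big(\langle x,2S\rangle-\langle x,S\rangle\big)+\max_j\sum_{j<l\le k}\big(-X_l(n)-\delta e_l\big).
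$$
By Kingman's bound, the last term has expectation at most $\delta$. By (5.17) for both values of $c$ and by Lemma 5.2, the preceding term has expectation at most $4\,\mathrm{err}+C\delta$. Using (5.17) and Lemma 5.2 once more, we arrive at
$$
d_W(x_k,\Lambda_\theta)\le C(\delta+\mathrm{err})\le C\big(\sqrt{n/k}+n^{13\eta}k^{3/2}n^{-1/2}\big).
$$
Since $x_k=L(n,k)+\beta(k-1)$, this is the assertion. ∎

### 5.2. Proof of Theorem 4.1

Here, the cancellation in Lemma 5.6 is not needed.

*Proof of Theorem 4.1.* We run the preceding argument with $\beta:=0$ and $\theta\downarrow0$. Lemmas 5.1–5.5 and Step 1 of Lemma 5.6 do not use the fourth moment or the particular values of these constants.

Let $p':=\min\{p,3\}$. In the first bracket of (5.11), we expand to second order only. The remainder is at most
$$
C\min\{T^{-1/2}|X(t)|^2,\ T^{-1}|X(t)|^3\}\le CT^{(1-p')/2}|X(t)|^{p'},
$$
and the same holds for $\xi$. The whole expression (5.12) is $O(T^{-1/2}Y_t^2)1_{\{\ell_i(t)>0\}}$. By (5.10), its sum over $t$ has expected absolute value at most
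$$
C\,\mathbb E\big[Y_1^2\min\{Y_1,\sqrt T\}\big]\le CT^{(3-p')/2}.
$$

Lemma 5.6 therefore holds with the bound $CT^{(3-p')/2}\le C(1+T^{-1/2}\Sigma^{4-p})$. With Lemma 5.4, we obtain (5.17) with
$$
\mathrm{err}=C\Big(\sqrt T+\frac nT+\frac{n\Sigma^{4-p}}{T^{3/2}}\Big)\le C\big(\sqrt{n/k}+n^\varepsilon k+n^{1+\varepsilon}k\Sigma^{1-p}\big).
$$
The auxiliary column is removed as before. ∎

### 5.3. Proof of Theorem 4.2

We show that a single large weight near the diagonal would destroy tightness.

*Proof of Theorem 4.2.* Let $k:=\lfloor n^a/4\rfloor$ and $c_n:=2\sqrt{nk}+\gamma k$. Let $\mathcal V$ be the set of sites $(t,i)$ with $n/3\le t\le2n/3$ and $|i-tk/n|\le k^{2/3}$. For these sites,
$$
\sqrt{(t-1)i}+\sqrt{(n-t)(k-i+1)}\ge\sqrt{nk}-C\Sigma .
$$
Let $B_{t,i}$ be the event that the passage time from $(1,1)$ to $(t-1,i)$ and the one from $(t+1,i)$ to $(n,k)$ add up to at least $c_n-z\Sigma$. Both rectangles are covered by the assumption. Hence, there is a $z$ such that, for large $n$ and all $(t,i)\in\mathcal V$,
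$$
\mathbb P(B_{t,i})\ge\frac12\qquad\text{and}\qquad \mathbb P\big(L(n,k)>c_n+z\Sigma\big)<\frac1{16}.
$$

Let $\pi_n:=\mathbb P(X>2z\Sigma)$, and suppose that $|\mathcal V|\pi_n\ge1/4$. Choose $\mathcal V'\subset\mathcal V$ with $s:=|\mathcal V'|\pi_n\in[1/4,1/2]$. Since $B_{t,i}$ is independent of $X_i(t)$, Bonferroni's inequality gives
$$
\mathbb P\big(L(n,k)>c_n+z\Sigma\big)\ge\mathbb P\Big(\bigcup_{(t,i)\in\mathcal V'}B_{t,i}\cap\{X_i(t)>2z\Sigma\}\Big)\ge\frac s2-\frac{s^2}2\ge\frac3{32},
$$
which is a contradiction. Therefore, $\pi_n\le C/(nk^{2/3})$. The claim follows because $nk^{2/3}$ is of order $\Sigma^{(6+4a)/(3-a)}$. ∎
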